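\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

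\begin{document}

\title[Growth of Sobolev norms for focusing NLS on $\T^2$]{Arbitrarily fast growth of Sobolev norms for the focusing cubic Nonlinear Schr\"odinger equation on the $2$D torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth solutions of the focusing cubic NLS on $\T^2$ which exist for all $t\ge0$ and satisfy
\[ \|\nabla u(t)\|_{L^2}\ge F(t),\qquad t\ge 0, \]
where $F$ is any prescribed nondecreasing function. Hence the global solutions of this equation obey no universal growth bound. The growth known before was logarithmic. The solutions consist of two ground state bubbles which travel in opposite directions and narrowly miss each other infinitely often. Each encounter slows down the collapse of the bubbles, and the growth is dictated by Diophantine properties of their path.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction \& Notation}

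The subject of this article is the construction of global solutions with rapidly growing Sobolev norms for the focusing cubic nonlinear Schr\"odinger equation
\begin{equation}\tag{NLS}\label{NLS}
i\partial_tu+\Delta u+|u|^2u=0\qquad\text{in }[0,\infty)\times\T^2,\quad \T^2=\R^2/\Z^2 .
\end{equation}

\noindent\emph{Local wellposedness}. Since $H^2(\T^2)$ is an algebra, \eqref{NLS} is locally wellposed in this space, and a solution with smooth data can be continued smoothly for as long as its $H^2$ norm is bounded. This is all we need; see Bourgain \cite{B93} for the theory in $H^s$, $s>0$. The flow conserves the mass and the energy
\[
M(u)=\int|u|^2\,dx,\qquad E(u)=\int\Big(\frac12|\nabla u|^2-\frac14|u|^4\Big)dx .
\]
The equation is mass-critical. Concentration is modeled on the ground state $Q$, the unique positive radial $H^1$ solution of
\[
\Delta Q-Q+Q^3=0\qquad\text{on }\R^2 .
\]
For a rapidly decaying function $f$ on $\R^2$ we denote its even periodization by
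\[
\Pi f(x)=\sum_{k\in\Z^2}\big(f(k+x)+f(k-x)\big).
\]
Our solutions have the form
\begin{equation}\label{form}
u(t)=\Pi\Big(\frac{1}{\lambda(t)}\,e^{i\gamma(t)+\frac i4\omega\cdot(x-X(t))}\,Q\Big(\frac{x-X(t)}{\lambda(t)}\Big)\Big)+\eta(t),
\end{equation}
that is, they consist of two bubbles of width $\lambda(t)$ at the points $\pm X(t)$.

We take the strategy from Schmid's construction \cite{Schmid} of type II blow up for the $3$D energy-critical NLS, which builds on Krieger--Schlag--Tataru \cite{KST}, Perelman \cite{P} and Ortoleva--Perelman \cite{OP}. One corrects the ground state by an elliptic iteration until the error vanishes to very high order, and then solves for the remainder backwards from the singular time. In the second step any fixed power of the scale may be lost. We prove the following.

\begin{Th}\label{main}
Let $F:[0,\infty)\to[1,\infty)$ be nondecreasing. Then \eqref{NLS} has a solution $u\in C^\infty([0,\infty)\times\T^2)$ with $M(u)=2M(Q)$ and
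\begin{equation}\label{growth}
\|\nabla u(t)\|_{L^2}\ge F(t)\qquad\text{for all }t\ge0 .
\end{equation}
It has the form \eqref{form} with continuous functions $\lambda,\gamma,X$ and fixed $x_0,\omega\in\R^2$, where
\[
0<\lambda(t)\le \frac1{F(t)},\qquad |2X(t)-x_0-t\omega|\le2\lambda(t),\qquad \lim_{t\to\infty}\big(\lambda(t)+\|\eta(t)\|_{H^1}\big)=0 .
\]
\end{Th}

The growth is visible in every Sobolev space above $L^2$.

\begin{Cor}\label{cor}
For every $s>0$ there is $c_s>0$ such that the solution of Theorem \ref{main} satisfies $\|u(t)\|_{H^s}\ge c_sF(t)^s$ for all $t\ge0$.
\end{Cor}

\begin{Rem}
(i) Theorem \ref{main} settles, for the focusing sign, the question of how fast the Sobolev norms of a global smooth solution on $\T^2$ can grow. No bound holds for all such solutions, be it polynomial, exponential or of any other kind. This remains so if the constant is allowed to depend on the solution and the bound is only required along a sequence of times.

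(ii) The proof uses the ground state in an essential way. It says nothing about the defocusing equation, for which Bourgain posed the growth problem, or about masses below $2M(Q)$. We also make no claim about negative times.
\end{Rem}

\subsection{Brief overview of the growth problem}
We recall the results closest to ours.

\smallskip
\noindent\emph{Upper bounds}. For the defocusing equation, and for \eqref{NLS} with $M(u)<M(Q)$, the conservation laws bound the $H^1$ norm. The higher norms then grow at most polynomially, see Bourgain \cite{B96}, Staffilani \cite{St} and Planchon--Tzvetkov--Visciglia \cite{PTV}. For $M(u)\ge M(Q)$ the energy gives no control, and finite time blow up occurs already at mass $M(Q)$, see Burq--G\'erard--Tzvetkov \cite{BGT}.

\smallskip
\noindent\emph{Lower bounds}. Bourgain \cite{B00} asked whether the defocusing cubic equation on $\T^2$ has unbounded orbits in $H^s$, $s>1$, and what their growth can be. Growth by a large finite factor was obtained by Colliander--Keel--Staffilani--Takaoka--Tao \cite{CKSTT}, and with time estimates by Guardia--Kaloshin \cite{GK}. Unbounded orbits were found by Hani \cite{H} for truncated nonlinearities, and by Hani--Pausader--Tzvetkov--Visciglia \cite{HPTV} on $\R\times\T^2$. For the cubic Szeg\H{o} equation, which is integrable and has no dispersion, G\'erard--Grellier \cite{GG} proved superpolynomial growth along sequences of times.

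\smallskip
\noindent\emph{Infinite time blow up}. For the focusing cubic equation on $\R^2$, Martel--Rapha\"el \cite{MR} constructed solutions with several strongly interacting bubbles and $\|\nabla u(t)\|_{L^2}\sim\log t$. Their pseudo-conformal images blow up in finite time as the bubbles collide. On $\T^2$, Chen \cite{Chen} recently constructed a solution of \eqref{NLS} with mass $M(Q)$ which concentrates at infinite time at a logarithmic rate. These two works are the closest to ours, and we know of no faster growth for \eqref{NLS} in the literature.

\smallskip
\noindent\emph{Result in this article}. We pass from logarithmic to arbitrary growth. The interaction law \eqref{law} below is that of \cite{MR}. The new ingredients are the use of recurrence on the torus to make two moving bubbles nearly collide again and again, and a maximum principle which controls the scale through all encounters at once.

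Several other tools are borrowed. Expansions of two-soliton states to high order appear in Krieger--Martel--Rapha\"el \cite{KMR}. The compactness argument goes back to Merle \cite{M}. The gauge in Section \ref{subsec:energy} is a form of the localized momentum of Martel--Merle \cite{MM}, and the higher norms are treated with modified energies in the spirit of \cite{PTV}. The line in Appendix \ref{app} is an inhomogeneous variant of Khintchine's singular systems \cite{Kh}.

\subsection{Notation and Outline}
Section \ref{sec:approx} contains the construction of a family of two-bubble states which is invariant under the flow up to errors of infinite order. Exact solutions are obtained in Section \ref{sec:exact}. The properties of the linearized operator used in both sections are collected in Section \ref{sec:spec}. The path of the bubbles is chosen in Appendix \ref{app}.

\smallskip
\noindent\textbf{The mechanism.} Let $\rho$ be the distance between the bubbles. To leading order the scale obeys
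\begin{equation}\label{law}
\lambda''\approx c\,\lambda^{-3}(\rho/\lambda)^{1/2}e^{-\rho/\lambda},\qquad c>0,
\end{equation}
while $2X(t)$ moves along a straight line $\zeta(t)$, so that $\rho(t)\approx\dist(\zeta(t),\Z^2)$. A bounded positive solution of \eqref{law} on $[0,\infty)$ is convex, hence nonincreasing. It must satisfy $\lambda\ll\rho$ at each encounter, since otherwise the force would be too large. Therefore $\lambda(t)\le\min_{[0,t]}\rho$. This minimum can be made to decay as fast as we please along a line which never meets $\Z^2$.

The estimate for the linearized flow loses the factor $\exp\big(C\int_0^t(\rho^{-1}+|\lambda'|/\lambda)\big)$. Our line is chosen so that this is a fixed power of $1/\lambda(t)$, which is the situation that the scheme of \cite{Schmid} can handle.

\smallskip
\noindent\textbf{Notation.} We write $f\lesssim g$ if $f\le Cg$, and $O(\lambda^\infty)$ for a quantity bounded by $C_N\lambda^N$ for every $N$. The symbol $o(1)$ refers to $\lambda\to0$. We set $\la f,g\ra=\re\int f\bar g$, on $\R^2$ or on $\T^2$, and
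\[
\Lambda=1+y\cdot\nabla,\qquad Lf=-\Delta f+f-Q^2(2f+\bar f),\qquad \|f\|_\lambda^2=\|f\|_{L^2}^2+\lambda^2\|\nabla f\|_{L^2}^2 .
\]
Let $\cY$ be the Fr\'echet space of smooth $f:\R^2\to\mathbb C$ with $\sup_y e^{\kappa|y|}|\partial^\alpha f(y)|<\infty$ for all $\kappa<1$ and all $\alpha$. We write $f=O_\cY(h)$ if each of these seminorms is $\lesssim h$. Finally, $\chi$ is a smooth radial cut-off, on $\R$ or $\R^2$, with $\chi(x)=1$ for $|x|\le\frac18$ and $\chi(x)=0$ for $|x|\ge\frac14$.

\section{Construction of approximate solutions near two ground states}\label{sec:approx}

The bubbles are described by parameters $p=(\gamma,\lambda,a,X,\xi)\in\R\times(0,\infty)\times\R\times\R^2\times\R^2$. Let $n\in\Z^2$ be a lattice point closest to $2X$, and put
\[
z=\frac{2X-n}{\lambda},\qquad y=\frac{x-X}{\lambda},\qquad \varphi(y)=\lambda\,\xi\cdot y+\frac{\lambda a}4|y|^2 .
\]
For a decaying function $f=f(y)$ we define two even functions on $\T^2$,
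\[
f_p=\Pi\big(\lambda^{-1}e^{i\gamma+i\varphi(y)}f(y)\big),\qquad [f]=\Pi\big(\lambda^{-1}f(y)\big).
\]
With a small constant $\lambda_1>0$, we work in the open set
\[
\cP=\big\{p:\ \lambda<\lambda_1,\ |a|<2,\ |\xi|<2,\ |z|>\tfrac53\log\tfrac1\lambda\big\}.
\]
The last condition gives
\begin{equation}\label{sep}
e^{-0.9|z|}\le\lambda^{3/2},\qquad e^{-0.95|z|}\lesssim\lambda^{3/2}|z|^{-2}.
\end{equation}
The centers of the bubbles form the set $\pm X+\Z^2$. The center $n-X$ has distance $\lambda|z|<1$ from $X$, and all other centers have distance at least $\max\{\frac12,\lambda|z|\}$ from $X$. Hence, for fixed $f,g,h\in\cY$,
\begin{equation}\label{cross}
\big|\la f_p,g_p\ra-2\la f,g\ra\big|+\big\|\lambda^2[f][g][h]-[fgh]\big\|_{L^2}\lesssim e^{-0.95|z|}.
\end{equation}

\begin{Prop}[Approximation]\label{prop:approx}
If $\lambda_1$ is small, there are smooth maps $P:\cP\to\cY$, $\mu:\cP\to\R$ and $\nu:\cP\to\R^2$ such that $U=U(p):=P_p$ has the following properties.

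\smallskip
\noindent{\rm(a)} $P-Q=O_\cY(\lambda^{3/2}/|z|)$ and $M(U)=2M(Q)+O(\lambda^\infty)$.

\smallskip
\noindent{\rm(b)} $|\mu|+|\nu|\lesssim e^{-0.95|z|}$ and
\begin{equation}\label{force}
\mu+\lambda^{13}\ge e^{-|z|}+8|\nu| .
\end{equation}

\noindent{\rm(c)} For a $C^1$ curve $p(t)$ in $\cP$, define $m=(m_1,\dots,m_5)\in\R^7$ by
\begin{equation}\label{defm}
\begin{gathered}
m_1=\lambda(\lambda'-a),\qquad m_2=\lambda(X'-2\xi),\qquad m_3=\lambda^2(\gamma'-|\xi|^2)-1-\lambda\xi\cdot m_2,\\
m_4=\lambda^3\xi'-\nu-\tfrac12\lambda a\,m_2,\qquad m_5=\lambda^3a'-\mu-\lambda a\,m_1,
\end{gathered}
\end{equation}
and let $\bM(m)=-im_1\Lambda-im_2\cdot\nabla-m_3-m_4\cdot y-\frac14m_5|y|^2$. Then
\begin{equation}\label{residual}
\lambda^2\big(i\partial_tU+\Delta U+|U|^2U\big)=\big(\bM(m)Q+e_1\big)_p+e_2,
\end{equation}
where $e_1=O_\cY(|m|\lambda/|z|)$ and $\|e_2\|_{H^k(\T^2)}=O(\lambda^\infty)$ for every $k$.
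\end{Prop}

The system $m=0$ is the precise version of \eqref{law}.

\subsection{The equation for the profile}
We first treat one pair of bubbles on $\R^2$. Fix $n$ and let $P,\mu,\nu$ be smooth functions on
\[
\Omega=\big\{(\lambda,a,\xi,z):\ 0<\lambda<\tfrac12,\ |a|<2,\ |\xi|<2,\ |z|>\tfrac53\log\tfrac1\lambda\big\},
\]
where \eqref{sep} still holds. Set $A(x)=\lambda^{-1}e^{i\gamma+i\varphi(y)}P(y)$ and $A^*(x)=A(n-x)$. Then
\[
A^*=\lambda^{-1}e^{i\gamma+i\varphi(y)}P^\sharp(y),\qquad\text{where}\qquad f^\sharp(y):=e^{i\varphi(-y-z)-i\varphi(y)}f(-y-z).
\]
For $V=A+A^*$ the error $i\partial_tV+\Delta V+|V|^2V$ equals $B+B^*$, with
\[
B=i\partial_tA+\Delta A+|A|^2A+2|A|^2A^*+A^2\overline{A^*}.
\]
As a function of $(t,x)$, the phase $\Theta=\gamma+\varphi(y)$ satisfies $\nabla\Theta=\xi+\frac12ay$ and
\[
\lambda^2\big(\partial_t\Theta+|\nabla\Theta|^2\big)=1+m_3+(\nu+m_4)\cdot y+\tfrac14(\mu+m_5)|y|^2 .
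\]
Using also $\lambda^2z'=\lambda(4\xi-az)+2m_2-m_1z$, we obtain
\begin{equation}\label{B}
\lambda^3e^{-i\Theta}B=\Psi+\bM(m)P+i\cD_mP,
\end{equation}
where
\begin{align*}
\Psi&=i\cD P+\Delta P-P+|P|^2P+2|P|^2P^\sharp+P^2\overline{P^\sharp}-\big(\nu\cdot y+\tfrac14\mu|y|^2\big)P,\\
\cD&=\lambda a\,\lambda\partial_\lambda+\lambda(4\xi-az)\cdot\partial_z+\lambda^{-1}(\mu\,\partial_a+\nu\cdot\partial_\xi),\\
\cD_m&=m_1\lambda\partial_\lambda+(2m_2-m_1z)\cdot\partial_z+(\lambda^{-1}m_5+am_1)\partial_a+(\lambda^{-1}m_4+\tfrac12am_2)\cdot\partial_\xi .
\end{align*}
Along with $\Psi$ we keep track of the mass defect
\[
\cM=\|V\|_{L^2(\R^2)}^2-2M(Q)=2\|P\|_{L^2}^2+2\la P,P^\sharp\ra-2M(Q).
\]
We have $\frac{d}{dt}\|V\|_{L^2}^2=2\im\int(B+B^*)\bar V=4\im\int B\bar V$. Through every point of $\Omega$ there passes a curve with $m=0$, and therefore
\begin{equation}\label{massid}
\cD\cM=4\im\int\Psi\,\overline{(P+P^\sharp)}\,dy\qquad\text{on }\Omega .
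\end{equation}

\begin{Def}
Let $\partial$ denote any product of the vector fields $\lambda\partial_\lambda,\partial_a,\partial_\xi,\partial_z$. For $k\in\frac12\Z$, a smooth map $f:\Omega\to\cY$ belongs to $S^k$ if
\[
\partial f=O_\cY\big(\lambda^ke^{-\kappa|z|}\big)\qquad\text{for all $\partial$ and all }\kappa<1 .
\]
The same symbol is used for scalar and vector valued functions on $\Omega$ with the corresponding bounds. We call $f:\Omega\to\cY$ \emph{bounded} if $\partial f=O_\cY(1)$ for all $\partial$.
\end{Def}

\begin{Lemma}\label{rules}
{\rm(i)} $S^k$ is stable under the vector fields above, under $\partial_y$, and under multiplication by bounded maps and by polynomials in the variables. Moreover $S^j\cdot S^k\subset S^{j+k+3/2}$.

{\rm(ii)} If $f,g,h$ are bounded, then $fgh^\sharp$ and $\int fh^\sharp dy$ belong to $S^0$. If in addition one of the factors comes from $S^k$, $k\ge0$, they belong to $S^{k+3/2}$. The same holds with complex conjugates.

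{\rm(iii)} If $\mu,\nu\in S^0$, then $\cD$ maps $S^k$ into $S^{k+1/2}$.
\end{Lemma}

\begin{proof}
Polynomial factors are absorbed by increasing $\kappa$. For a product we take $\kappa=0.9$ in one factor and use \eqref{sep}. This proves (i), and (iii) follows. The phase in $h^\sharp$ is $\lambda$ times a real polynomial, so its derivatives only produce polynomial factors. Then (ii) follows from $|y|+|y+z|\ge|z|$ and \eqref{sep}.
\end{proof}

We say that $(P,\mu,\nu)$ has \emph{order} $k\ge0$ if $P-Q,\mu,\nu\in S^0$ and $\Psi,\cM\in S^k$.

Suppose that $P-Q,\mu,\nu\in S^0$ and that we add a correction $(f,\tilde\mu,\tilde\nu)\in S^k$, $k\ge0$. The new error and the new mass defect satisfy
\begin{equation}\label{variation}
\Psi_{\rm new}-\Psi+Lf+\big(\tilde\nu\cdot y+\tfrac14\tilde\mu|y|^2\big)Q\in S^{k+1/2},\qquad
\cM_{\rm new}-\cM-4\la f,Q\ra\in S^{k+1/2}.
\end{equation}
Indeed, $\cD P$ changes by $\cD_{\rm new}f+\lambda^{-1}(\tilde\mu\partial_a+\tilde\nu\cdot\partial_\xi)(P-Q)\in S^{k+1/2}$. Every other term which is not displayed in \eqref{variation} is either a product of an element of $S^k$ with one of $S^0$, or is covered by Lemma \ref{rules}(ii). Hence it lies in $S^{k+3/2}$.

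\subsection{The first correction and the induction step}
We start from $(P,\mu,\nu)=(Q,0,0)$. Write $Q^z(y)=Q(y+z)$ and $I(z)=\int QQ^z$. Since the phase in $Q^\sharp$ is $\lambda$ times a polynomial, the initial errors satisfy
\begin{equation}\label{initial}
\Psi_0-3Q^2Q^z\in S^1,\qquad \cM_0-2I(z)\in S^1 .
\end{equation}
In particular $(Q,0,0)$ has order $0$.

\begin{Lemma}\label{step}
If $(P,\mu,\nu)$ has order $k$, there is a correction $(f_k,\mu_k,\nu_k)\in S^k$ such that $(P+f_k,\mu+\mu_k,\nu+\nu_k)$ has order $k+\frac12$. It is obtained from $(\Psi,\cM)$ by a fixed continuous linear map, and
\begin{equation}\label{munu}
\mu_k=\frac{2\cM-4\la\Psi,\Lambda Q\ra}{\|yQ\|_{L^2}^2},\qquad \nu_k=-\frac{2\la\Psi,\nabla Q\ra}{M(Q)} .
\end{equation}
\end{Lemma}

\begin{proof}
By \eqref{massid} and Lemma \ref{rules},
\[
\la\Psi,iQ\ra=\tfrac14\cD\cM-\im\int\Psi\,\overline{(P-Q+P^\sharp)}\,dy\in S^{k+1/2}.
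\]
Thus $g=\Psi-M(Q)^{-1}\la\Psi,iQ\ra\,iQ$ is orthogonal to $iQ$, and $\Psi-g\in S^{k+1/2}$. Lemma \ref{invert} provides a solution in $S^k$ of
\[
Lf_k+\big(\nu_k\cdot y+\tfrac14\mu_k|y|^2\big)Q=g,\qquad 4\la f_k,Q\ra=-\cM,
\]
which satisfies \eqref{munu}. We conclude by \eqref{variation}.
\end{proof}

Iterating the Lemma, we obtain corrections $(f_k,\mu_k,\nu_k)\in S^k$ for $k=0,\frac12,1,\dots$. Since the leading terms in \eqref{initial} do not depend on $(a,\xi)$, we have $\partial_af_0,\partial_\xi f_0\in S^1$.

\subsection{The final approximation}
We now prove Proposition \ref{prop:approx}.

If $f\in S^k$, then $\chi(\lambda/\epsilon)f\to0$ in every seminorm of $S^{k-1/2}$ as $\epsilon\to0$, and $(1-\chi(\lambda/\epsilon))f$ lies in all $S^j$. Also $(1-\chi(\lambda z))f$ lies in all $S^j$, because $|z|\ge(8\lambda)^{-1}$ on its support. By Borel's argument we can therefore choose $\epsilon_k\to0$ such that
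\[
(P,\mu,\nu):=(Q,0,0)+\chi(\lambda z)\sum_k\chi(\lambda/\epsilon_k)\,(f_k,\mu_k,\nu_k)
\]
differs, for each $k$, from the triple of order $k$ by an element of $S^k$. By \eqref{variation},
\begin{equation}\label{flat}
\Psi,\ \cM\in\bigcap_kS^k,\qquad\text{and also}\qquad P-Q,\ \mu,\ \nu\in S^0,\qquad \partial_aP,\ \partial_\xi P\in S^{1/2}.
\end{equation}
As $(P,\mu,\nu)=(Q,0,0)$ for $|2X-n|\ge\frac14$, these functions are smooth on $\cP$ and do not depend on the choice of the closest lattice point.

We have $U=\sum_{k\in\Z^2}V(\cdot+k)$. Centers belonging to different translates of $V$ are at distance at least $\frac12$. Thus the products of different translates contribute $O(\lambda^\infty)$ to $M(U)$, and to $|U|^2U$ in every $H^k$. Now (a) follows from \eqref{flat} and \eqref{sep}. By \eqref{B}, equation \eqref{residual} holds with
\[
e_1=\bM(m)(P-Q)+i\cD_mP,
\]
and with $e_2$ the sum of $\Psi_p$ and the products just mentioned. By \eqref{flat}, $e_1$ is linear in $m$ with coefficients in $S^{-1/2}$. So \eqref{sep} gives (c).

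It remains to prove \eqref{force}. If $|z|\ge30\log\frac1\lambda$, then $|\mu|+|\nu|+e^{-|z|}\lesssim\lambda^{15}$ and there is nothing to show. Otherwise, taking $\kappa=1-\frac1{120}$, we see that elements of $S^{1/2}$ are $O(\lambda^{1/4}e^{-|z|})$. By \eqref{Qasym} we have $QQ^z\lesssim e^{-|z|}$, so that
\[
|\la Q^2Q^z,\Lambda Q\ra|+|\la Q^2Q^z,\nabla Q\ra|\lesssim e^{-|z|}.
\]
Hence \eqref{initial} and \eqref{munu} give
\[
\mu=4\|yQ\|_{L^2}^{-2}\,I(z)+O(e^{-|z|}),\qquad \nu=O(e^{-|z|}).
\]
Consider the rectangle of points $y=-\tau z+v$ with $\frac13\le\tau\le\frac23$, $v\perp z$ and $|v|\le|z|^{1/2}$. There $|y|+|y+z|\le|z|+3$, and so $QQ^z\gtrsim|z|^{-1}e^{-|z|}$. It follows that $I(z)\gtrsim|z|^{1/2}e^{-|z|}$. Since $|z|$ is large when $\lambda_1$ is small, we obtain \eqref{force}. \qed

\section{Completion to exact solutions}\label{sec:exact}

Fix $F$. Lemma \ref{line} provides a line $\zeta(t)=x_0+t\omega$ with $|\omega|\le2$ and a constant $K$, such that the functions
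\[
\rho(t)=\dist(\zeta(t),\Z^2),\qquad \rho_*(t)=\min_{[0,t]}\rho
\]
satisfy, for all $t\ge0$,
\begin{equation}\label{dioph}
0<\rho_*(t)\le\frac1{F(t)},\qquad \int_0^t\frac{ds}{\rho(s)}\le K\log\frac1{\rho_*(t)} .
\end{equation}
Since $\rho\le1$, this implies $\rho_*(t)\le e^{-t/K}$.

Let $\ell_0>0$ be small. Let $T\ge1$ be a time with $\rho(T)\ge\frac14$. Such times are unbounded, since the discs of radius $\frac14$ around the lattice points are disjoint. For $0<\sigma\le\ell_0$ let $u_\sigma$ be the smooth even solution of \eqref{NLS} with
\[
u_\sigma(T)=U(p_\sigma),\qquad p_\sigma=\big(0,\ \sigma,\ 0,\ \tfrac12\zeta(T),\ \tfrac14\omega\big).
\]
Unless stated otherwise, the constants in this section may depend on the line but not on $T$, $\sigma$, $\ell_0$, and the required smallness of $\ell_0$ does not depend on $T$ or $\sigma$.

\subsection{The system for the remainder}
We decompose $u=U(p)+\eps$ and impose the seven conditions
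\begin{equation}\label{orth}
\la\eps,Z_p\ra=0\qquad\text{for }Z\in\cZ:=\{|y|^2Q,\ y_1Q,\ y_2Q,\ iQ,\ i\Lambda Q,\ i\partial_1Q,\ i\partial_2Q\}.
\end{equation}
By \eqref{residual}, along any $C^1$ curve $p(t)$ we have
\begin{equation}\label{epseq}
\lambda^2\partial_t\eps=i\lambda^2\big(\Delta\eps+2|U|^2\eps+U^2\bar\eps+\mathcal N\big)+\big(i\bM(m)Q+ie_1\big)_p+ie_2,
\end{equation}
where $\mathcal N=2U|\eps|^2+\bar U\eps^2+|\eps|^2\eps$.

\begin{Lemma}\label{mod}
Suppose that $p\in\cP$, that $\lambda$ is small, and that $\|u-U(p)\|_{H^2}\le\lambda$. Then the Jacobian of $p\mapsto(\la u-U(p),Z_p\ra)_{Z\in\cZ}$ is invertible. If a smooth solution $u(t)$ and a continuous curve $p(t)$ satisfy these assumptions and \eqref{orth} on an interval, then $p$ is smooth and
\begin{equation}\label{mest}
|m|\lesssim\|\eps\|_{L^2}+O(\lambda^\infty).
\end{equation}
\end{Lemma}

\begin{proof}
Consider any $C^1$ curve through $p$. Then $\lambda\|U\|_{L^\infty}+\lambda^2\|\Delta Z_p\|_{L^2}\lesssim1$ and $\lambda^2\|\partial_tZ_p\|_{L^2}\lesssim1+|m|$. Hence \eqref{epseq} and \eqref{cross} give
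\[
\lambda^2\frac d{dt}\la\eps,Z_p\ra=2\la i\bM(m)Q,Z\ra+o(1)|m|+O(\|\eps\|_{L^2})+O(\lambda^\infty).
\]
For $Z=|y|^2Q,\ yQ,\ i\nabla Q,\ i\Lambda Q,\ iQ$, the pairing $\la i\bM(m)Q,Z\ra$ equals, respectively,
\[
-\|yQ\|_{L^2}^2m_1,\quad -\tfrac12M(Q)m_2,\quad \tfrac12M(Q)m_4,\quad \tfrac14\|yQ\|_{L^2}^2m_5,\quad -M(Q)m_3-\tfrac14\|yQ\|_{L^2}^2m_5 .
\]
This is an invertible linear function of $m$, and $m$ is an invertible affine function of $p'$. So the Jacobian is invertible. The implicit function theorem shows that $p$ is smooth, and \eqref{mest} follows from \eqref{orth}.
\end{proof}

The scale $\lambda$ is convex only up to small errors. We therefore compare it with the function $\ell$ defined by
\begin{equation}\label{defl}
\ell(T)=\sigma,\qquad \ell'(t)=a(t)-2\int_t^T\lambda(s)^{10}\,ds .
\end{equation}
Let $H(\ell)=\frac74\ell\log\frac1\ell$. This function is increasing for small $\ell$.

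\begin{Def}
We call $u_\sigma$ \emph{controlled} on $[t_1,T]\subset[0,T]$ if it exists on this interval and there is a continuous curve $p:[t_1,T]\to\cP$ with $p(T)=p_\sigma$ for which \eqref{orth} holds and
\begin{gather}
\|\eps\|_{H^2}\le\lambda^{20},\qquad |\lambda-\ell|\le\ell^2,\qquad |2X-\zeta|\le\ell,\qquad |\xi|\le1,\label{A1}\\
|a|\le1,\qquad H(\ell)\le\rho_*,\qquad 0<\ell\le\ell_0 .\label{A2}
\end{gather}
\end{Def}

These bounds imply
\begin{equation}\label{zrho}
\big|\lambda|z|-\rho\big|\le\ell,\qquad \lambda|z|=(1+o(1))\rho,\qquad |z|\ge1.7\log\tfrac1\lambda .
\end{equation}
In particular the inequalities defining $\cP$ hold with a margin.

\begin{Prop}\label{apriori}
Let $\ell_0$ be small and let $u_\sigma$ be controlled on $[t_1,T]$. Then $\ell$ is convex and nonincreasing, and on $[t_1,T]$ we have
\begin{gather}
\lambda^{-3}e^{-|z|}\le\ell''\lesssim\ell^{-3}e^{-\rho/(2\ell)}+\ell^{10},\label{lpp}\\
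|a-\ell'|+|\lambda-\ell|\lesssim\ell^8,\qquad |4\xi-\omega|\le\tfrac12|\ell'|,\qquad |2X-\zeta|\le\tfrac23\ell,\label{par}\\
\|\eps\|_{H^k}=O(\lambda^\infty)\quad\text{for every }k .\label{epsflat}
\end{gather}
In particular all inequalities in \eqref{A1} are strict.
\end{Prop}

The proof occupies the next three subsections.

\subsection{Estimates for the parameters}
By \eqref{mest} and \eqref{A1} we have $|m|\lesssim\lambda^{20}$. Hence
\begin{equation}\label{ode}
|\lambda'-a|+|X'-2\xi|+|a'-\lambda^{-3}\mu|+|\xi'-\lambda^{-3}\nu|\lesssim\lambda^{17},\qquad \lambda^2\gamma'=1+O(\lambda^2).
\end{equation}
Since $\ell''=a'+2\lambda^{10}$, Proposition \ref{prop:approx}(b) gives the upper bound in \eqref{lpp} as well as
\begin{equation}\label{convex}
\ell''\ge\lambda^{-3}e^{-|z|}+8|\xi'| .
\end{equation}
As $\ell'(T)=0$, the function $\ell$ is convex and nonincreasing. From $\ell\le\rho_*\le e^{-t/K}$ we infer
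\begin{equation}\label{integ}
\int_t^T\ell(s)^{N+1}ds\le K\,\ell(t)^N,\qquad N\ge0 .
\end{equation}
The first bound in \eqref{par} now follows from \eqref{defl} and \eqref{ode}. Integrating \eqref{convex} from $t$ to $T$ gives the second. One more integration gives $|2X-\zeta|\le\frac12\ell+O(\ell^8)$, which proves the third.

Define
\[
\vartheta=\lambda^2\Big(\frac1\rho+\frac{|a|}\lambda\Big).
\]
By \eqref{sep} and \eqref{zrho},
\begin{equation}\label{theta}
\lambda^2+\frac\lambda{|z|}+|z|e^{-0.95|z|}\lesssim\vartheta\lesssim\lambda .
\end{equation}
We have $|a|/\lambda\lesssim-\ell'/\ell+\ell$ and $\ell\le\rho_*$. Therefore \eqref{dioph} yields
\begin{equation}\label{loss}
\int_{t_1}^t\frac{\vartheta}{\lambda^2}\,ds\lesssim\log\frac1{\ell(t)},\qquad t_1\le t\le T .
\end{equation}

\subsection{The energy estimate}\label{subsec:energy}
We prove \eqref{epsflat} for $k=1$. The bubbles have different velocities, which we remove by a local gauge. Set
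\[
\psi=\Pi\Big(\chi\Big(\frac{x-X}\rho\Big)\,\xi\cdot(x-X)\Big),\qquad w=e^{-i(\gamma+\psi)}\eps,\qquad D_t=\partial_t+2\nabla\psi\cdot\nabla .
\]
By \eqref{zrho} the summands in $\psi$ have disjoint supports, and $\psi=\xi\cdot(x-X)$ for $|x-X|\le\rho/8$. The function $\rho$ is Lipschitz, and time derivatives are taken almost everywhere. We have
\begin{equation}\label{psi}
|\nabla^j\psi|\lesssim\rho^{1-j},\qquad \lambda^2|\partial_t\psi|+\lambda^3|\nabla\partial_t\psi|\lesssim\lambda^2(1+\rho|\xi'|)\lesssim\lambda^2+|z||\nu|\lesssim\vartheta .
\end{equation}
In particular $\|w\|_\lambda$ and $\|\eps\|_\lambda$ are comparable.

\smallskip
\noindent\emph{Step 1: The equation for $w$}. Let $f\in\cY$. Since $\psi$ is even and periodic,
\[
e^{-i(\gamma+\psi)}f_p=[f]+[\tilde f],\qquad \tilde f(y)=\big(e^{i\varphi(y)-i\psi(X+\lambda y)}-1\big)f(y).
\]
For $|y|\le\rho/(8\lambda)$ the phase $\varphi-\psi$ equals $\frac14\lambda a|y|^2$. For $|y|\ge\rho/(8\lambda)$ the phase and its $y$-gradient are $O(\lambda|y|^2)$, and there $\lambda\le8\vartheta|y|$. Thus $|\tilde f|+|\nabla\tilde f|\lesssim\vartheta e^{-|y|/2}$, and
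\begin{equation}\label{gauge}
\|[\tilde f]\|_\lambda+\lambda\|[\tilde f]\|_{L^\infty}+\lambda^2\|\nabla[\tilde f]\|_{L^\infty}\lesssim\vartheta .
\end{equation}
Let $R=[Q]$. By Proposition \ref{prop:approx}(a), the difference $e^{-i(\gamma+\psi)}U-R$ also obeys the bounds in \eqref{gauge}. Further,
\[
\lambda^2\|\mathcal N\|_\lambda\lesssim\lambda\|\eps\|_{L^\infty}\|\eps\|_\lambda\lesssim\vartheta\|\eps\|_\lambda,
\]
and
\[
e^{-i(\gamma+\psi)}(\partial_t-i\Delta)\eps=D_tw-i\Delta w+(\Delta\psi)w+i\big(\gamma'+\partial_t\psi+|\nabla\psi|^2\big)w .
\]
We insert this into \eqref{epseq} and use \eqref{mest}, \eqref{ode}, \eqref{theta}, \eqref{psi} and \eqref{gauge}. The result is
\begin{equation}\label{weq}
\lambda^2D_tw=-i\cL w+[i\bM(m)Q]+r,\qquad \|r\|_\lambda\lesssim\vartheta\|w\|_\lambda+O(\lambda^\infty),
\end{equation}
where
\begin{equation}\label{defL}
\cL w=-\lambda^2\Delta w+w-\lambda^2R^2(2w+\bar w).
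\end{equation}

\smallskip
\noindent\emph{Step 2: Coercivity}. We have $\sigma\le\ell(t)$. So conservation of mass and Proposition \ref{prop:approx}(a) give $2\la\eps,U\ra+\|\eps\|_{L^2}^2=O(\lambda^\infty)$. Together with \eqref{orth} and \eqref{gauge}, this shows
\begin{equation}\label{almost}
|\la w,[Z]\ra|\lesssim\vartheta\|w\|_{L^2}+O(\lambda^\infty),\qquad Z\in\cZ\cup\{Q\}.
\end{equation}
Let $\cE=\la\cL w,w\ra$. By Lemma \ref{coerc},
\begin{equation}\label{coe}
\|w\|_\lambda^2\lesssim|\cE|+O(\lambda^\infty).
\end{equation}

\smallskip
\noindent\emph{Step 3: The derivative of $\cE$}. For any density $h$ we have $\frac d{dt}\int h=\int(D_th+2h\Delta\psi)$. Also $D_t\nabla w=\nabla D_tw-2\nabla^2\psi\,\nabla w$. Therefore
\[
\big|\cE'-2\la\cL w,D_tw\ra\big|\lesssim\Big(\frac{|\lambda'|}\lambda+\|\nabla^2\psi\|_{L^\infty}+\|D_t(\lambda R)\|_{L^\infty}\Big)\|w\|_\lambda^2 .
\]
The operator $D_t$ commutes with $\Pi$, so that
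\[
D_t(\lambda R)=\lambda^{-1}\,\Pi\big((2\nabla\psi-X'-\lambda'y)\cdot\nabla Q(y)\big).
\]
Here $\nabla\psi-\xi$ is bounded and vanishes for $|y|\le\rho/(8\lambda)$, hence it is $O(\lambda|y|/\rho)$. By \eqref{ode} and \eqref{psi}, the bracket above is thus $O(\vartheta/\lambda^2)$.

We now use \eqref{weq}. The first term drops out, since $\la\cL w,i\cL w\ra=0$. For the last one, $|\la\cL w,r\ra|\lesssim\|w\|_\lambda\|r\|_\lambda$. For the middle term we have, by \eqref{cross}, \eqref{theta} and \eqref{null},
\[
\cL[i\bM(m)Q]=\big[-2m_1Q+2i\,m_4\cdot\nabla Q+i\,m_5\Lambda Q\big]+O_{L^2}(\vartheta|m|).
\]
As $\cL$ is symmetric, \eqref{almost} and \eqref{mest} give $|\la\cL w,[i\bM(m)Q]\ra|\lesssim\vartheta\|w\|_{L^2}^2+O(\lambda^\infty)$. With \eqref{coe} we arrive at
\[
|\cE'|\le C_0\frac{\vartheta}{\lambda^2}|\cE|+C_N\ell^N\qquad\text{for every }N,
\]
where $C_0$ does not depend on $N$. Since $\cE(T)=0$, Gronwall's inequality, \eqref{loss} and \eqref{integ} yield
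\[
|\cE(t)|\le C_N\int_t^T\ell(s)^{N-C_1}ds\le KC_N\,\ell(t)^{N-C_1-1},\qquad N\ge C_1+1,
\]
with $C_1$ independent of $N$. By \eqref{coe}, $\|\eps\|_{H^1}=O(\lambda^\infty)$. By \eqref{mest}, also $m=O(\lambda^\infty)$.

\subsection{Higher Sobolev norms}
Let $k\ge2$ and assume $\|\eps\|_{H^{k-1}}=O(\lambda^\infty)$. Let $|\alpha|=k$ and $v=\partial^\alpha\eps$, so that $\|v\|_{H^{-1}}=O(\lambda^\infty)$. The function $\partial_tU$ and the spatial derivatives of $U$ are bounded by powers of $1/\lambda$. The tame product estimate and $\|\eps\|_{L^\infty}\lesssim\lambda^{20}$ give $\|\mathcal N\|_{H^k}\lesssim\lambda\|\eps\|_{H^k}+O(\lambda^\infty)$. Hence, by \eqref{epseq},
\[
\partial_tv=i\big(\Delta v+2|U|^2v+U^2\bar v\big)+G,\qquad \|G\|_{L^2}\lesssim\lambda\|\eps\|_{H^k}+O(\lambda^\infty),
\]
and so
\[
\frac d{dt}\|v\|_{L^2}^2=-2\im\int U^2\bar v^2+2\la G,v\ra .
\]
To cancel the first term, let $J=\re\int U^2\bar v\,(1-\Delta)^{-1}\bar v$. Then $|J|\lesssim\lambda^{-C}\|v\|_{H^{-1}}^2=O(\lambda^\infty)$. We differentiate $J$, insert the equation for $v$, integrate by parts and use $\Delta(1-\Delta)^{-1}=-1+(1-\Delta)^{-1}$. This gives
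\[
J'=-2\im\int U^2\bar v^2+O\Big(\lambda^{-C}\|v\|_{H^{-1}}\big(\|v\|_{L^2}+\|G\|_{L^2}\big)\Big).
\]
Thus $|\frac d{dt}(\|v\|_{L^2}^2-J)|\lesssim\lambda\|\eps\|_{H^k}^2+O(\lambda^\infty)$. We sum over $\alpha$ and integrate, using $\eps(T)=0$ and \eqref{integ}. For every $N$ we obtain
\[
\|\eps(t)\|_{H^k}^2\le C_{k,N}\,\ell(t)^N+C_k\int_t^T\ell(s)\|\eps(s)\|_{H^k}^2\,ds .
\]
Since $\ell$ is nonincreasing and $\int\ell\le K$, Gronwall's inequality gives \eqref{epsflat}. The proof of Proposition \ref{apriori} is complete. \qed

\subsection{The choice of the final scale}

\begin{Prop}\label{shoot}
Let $\ell_0$ be small. For every $T\ge1$ with $\rho(T)\ge\frac14$, there is $\sigma\in(0,\ell_0]$ such that $u_\sigma$ is controlled on $[0,T]$, with $\ell(0)=\ell_0$ and $|\ell'|\le2\ell_0$.
\end{Prop}

\begin{proof}
Let $\Sigma$ be the set of $\sigma\in(0,\ell_0]$ for which $u_\sigma$ is controlled on $[0,T]$.

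\smallskip
\noindent\emph{Step 1: $\Sigma$ is not empty}. Let $\sigma$ be very small, depending on $T$ and $\ell_0$. By Lemma \ref{mod} and the implicit function theorem, $u_\sigma$ is controlled with $\ell\le2\sigma$ on some interval $[t_1,T]$. On any such interval $\rho\ge\rho_*(T)>0$, so \eqref{lpp} gives $\ell''\lesssim\sigma^{10}$. Hence $|\ell'|\le\sigma$ and $\ell\le\frac32\sigma$. Together with Proposition \ref{apriori}, this shows that all inequalities in \eqref{A1} and \eqref{A2} are strict. Moreover $u_\sigma$ stays bounded in $H^2$, since $\ell\ge\sigma$. By continuity we can take $t_1=0$.

\smallskip
\noindent\emph{Step 2: $\Sigma$ is closed in $(0,\ell_0]$}. Let $\sigma_j\in\Sigma$ converge to $\sigma>0$. The corresponding scales are bounded below on $[0,T]$. So the $u_{\sigma_j}$ are bounded in every $H^k$ by \eqref{epsflat}, and the parameter curves are uniformly Lipschitz by \eqref{ode}. A subsequence converges, and by uniqueness the limit of the solutions is $u_\sigma$. The conditions \eqref{orth}, \eqref{A1}, \eqref{A2} pass to the limit, and the limiting curve lies in $\cP$ by \eqref{zrho}.

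\smallskip
\noindent\emph{Step 3: If $\sigma\in\Sigma$, then $|\ell'|\le2\ell_0$, $|a|<1$ and $H(\ell)<\rho_*$ on $[0,T]$}. On $[0,1]$ we have $\rho\ge\rho_*(1)$, so that $\ell''\le\ell_0$ by \eqref{lpp}. Convexity gives $|\ell'(1)|\le\ell_0$. Therefore $|\ell'|\le|\ell'(0)|\le2\ell_0$ on $[0,T]$, and $|a|<1$ by \eqref{par}.

Suppose that $H(\ell(t))=\rho_*(t)$ for some $t$. Choose $t_2\le t$ with $\rho(t_2)=\rho_*(t)$. Since $\ell$ is nonincreasing and $H(\ell)\le\rho$, we have $H(\ell(t_2))=\rho(t_2)$. We may assume $H(\ell_0)<\min\{\rho(0),\frac14\}$, and then $0<t_2<T$. Let $n$ be the lattice point closest to $\zeta(t_2)$. The function $|\zeta-n|-H(\ell)$ is nonnegative, vanishes at $t_2$, and is $C^2$ near $t_2$. Hence, at $t_2$,
\[
H'(\ell)\,\ell''-\frac{7(\ell')^2}{4\ell}\le\frac{d^2}{dt^2}|\zeta-n|\le\frac{|\omega|^2}{\rho}\le\frac4\ell .
\]
As $H'(\ell)\ge1$, it follows that $\ell''(t_2)\le5/\ell(t_2)$. On the other hand, $\rho=H(\ell)$, \eqref{A1} and \eqref{zrho} give $|z|\le\frac74\log\frac1\ell+2$ at $t_2$. So by \eqref{lpp},
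\[
\ell''(t_2)\ge\lambda^{-3}e^{-|z|}\gtrsim\ell(t_2)^{-5/4}.
\]
For small $\ell_0$ this is a contradiction.

\smallskip
\noindent\emph{Step 4: Conclusion}. Let $\sigma=\max\Sigma$, and suppose that $\ell(0)<\ell_0$. Then $\sigma<\ell_0$, and all inequalities in \eqref{A1}, \eqref{A2} are strict on $[0,T]$, by Proposition \ref{apriori} and Step 3. For $\tilde\sigma$ near $\sigma$, the solution $u_{\tilde\sigma}$ is close to $u_\sigma$ in $C([0,T],H^2)$. By Lemma \ref{mod} and the implicit function theorem, it satisfies \eqref{orth} with a nearby parameter curve. By local uniqueness this curve ends at $p_{\tilde\sigma}$. Thus $\tilde\sigma\in\Sigma$, which contradicts the maximality of $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $T_j\to\infty$ with $\rho(T_j)\ge\frac14$. Let $u_j,p_j,\ell_j$, $j\ge1$, be given by Proposition \ref{shoot}. The $\ell_j$ are uniformly Lipschitz. Along a subsequence they converge locally uniformly to a nonincreasing function $\ell\ge0$ with $\ell(0)=\ell_0$.

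We claim that $\ell>0$ on $[0,\infty)$. Otherwise, let $t_*>0$ be its first zero. Since $\rho\ge\rho_*(t_*+1)>0$ on $[0,t_*+1]$, \eqref{lpp} shows that
\[
0\le\ell_j''\le\ell_j\qquad\text{on }[t_*-\delta,t_*+1]
\]
for some $\delta>0$ and all large $j$. By monotonicity and convexity, both $\ell_j(t_*+1)$ and $|\ell_j'(t_*+1)|$ are at most $\ell_j(t_*)$, which tends to $0$. Gronwall's inequality gives $\ell_j(t_*-\delta)\to0$, contrary to the choice of $t_*$.

So the scales are bounded below on compact time intervals, uniformly in $j$. By \eqref{epsflat} and the equation, the $u_j$ are bounded in $C^\infty_{\rm loc}([0,\infty)\times\T^2)$. By \eqref{ode}, the $p_j$ are locally uniformly Lipschitz. We reduce $\gamma_j(0)$ modulo $2\pi$ and pass to a subsequence. In the limit we obtain a smooth solution $u$ on $[0,\infty)$ and a continuous curve $p$, which satisfy \eqref{A1} and \eqref{A2}. In particular
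\[
|2X-\zeta|\le2\lambda,\qquad \lambda\le\rho_*\le\min\{1/F,\ e^{-t/K}\}.
\]
Since $\ell_j(T_j)\to0$, Proposition \ref{prop:approx}(a) gives $M(u)=2M(Q)$.

By convexity, $|\ell_j'(t)|\le\ell_0\min\{2,1/t\}$. Define $\eta$ by \eqref{form}. Then Proposition \ref{prop:approx}(a) and \eqref{par} give
\[
\|\eta(t)\|_{H^1}\lesssim\|\eps\|_{H^1}+|a|+|4\xi-\omega|+\lambda^{1/2}\lesssim\frac{\ell_0}{1+t}+\lambda(t)^{1/2},
\]
which tends to $0$. Finally, $\lambda^2\|\nabla u\|_{L^2}^2=2\|\nabla Q\|_{L^2}^2+o(1)$ by \eqref{cross}. Using $H(\ell)\le\rho_*$, we conclude that
\[
\|\nabla u(t)\|_{L^2}\gtrsim\frac1{\ell(t)}\ge\frac{\log(1/\ell_0)}{\rho_*(t)}\ge F(t)\log\frac1{\ell_0}.
\]
For small $\ell_0$ this is \eqref{growth}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $s\ge1$, interpolate between $L^2$ and $H^s$ and use \eqref{growth}. Let $0<s<1$. Since $\eta$ is small in $L^2$, the $L^2$ norm of $u(t)$ on the disc $|x-X(t)|\le\lambda(t)$ is bounded below. The H\"older and Sobolev inequalities give $1\lesssim\lambda^s\|u\|_{L^{2/(1-s)}}\lesssim\lambda^s\|u\|_{H^s}$.
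\end{proof}

\section{Spectral properties of the linearized operator}\label{sec:spec}

We have $Lf=L_+\re f+iL_-\im f$, with $L_+=-\Delta+1-3Q^2$ and $L_-=-\Delta+1-Q^2$. The following facts are classical, see Weinstein \cite{W} and Kwong \cite{Kw}, and also \cite[Section 1.5]{MR}. The ground state belongs to $\cY$ and satisfies
\begin{equation}\label{Qasym}
(1+|y|)^{-1/2}e^{-|y|}\lesssim Q(y),\qquad Q(y)+|\nabla Q(y)|\lesssim(1+|y|)^{-1/2}e^{-|y|}.
\end{equation}
The operators $L_\pm$ have essential spectrum $[1,\infty)$. The kernel of $L_+$ is spanned by $\partial_1Q,\partial_2Q$, and that of $L_-\ge0$ by $Q$. Moreover
\begin{equation}\label{null}
L_+\Lambda Q=-2Q,\qquad L_-(yQ)=-2\nabla Q,\qquad L_-(|y|^2Q)=-4\Lambda Q .
\end{equation}
Finally, there are $c,C>0$ such that for all $f\in H^1(\R^2)$
\begin{equation}\label{wein}
\la Lf,f\ra\ge c\|f\|_{H^1}^2-C\big(\la f,Q\ra^2+|\la f,yQ\ra|^2+\la f,|y|^2Q\ra^2+\la f,iQ\ra^2\big).
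\end{equation}

\begin{Lemma}\label{invert}
Let $b\in\R$, and let $g\in\cY$ satisfy $\la g,iQ\ra=0$. Put
\[
\mu=\frac{2b-4\la g,\Lambda Q\ra}{\|yQ\|_{L^2}^2},\qquad \nu=-\frac{2\la g,\nabla Q\ra}{M(Q)} .
\]
Then there is $f\in\cY$, depending linearly and continuously on $(g,b)$, such that
\[
Lf+\big(\nu\cdot y+\tfrac14\mu|y|^2\big)Q=g,\qquad 4\la f,Q\ra=-b .
\]
\end{Lemma}

\begin{proof}
Let $h=g-(\nu\cdot y+\frac14\mu|y|^2)Q$. Since $\la y_jQ,\partial_jQ\ra=-\frac12M(Q)$, the function $h$ is orthogonal to $\ker L$. Let $f\perp\ker L$ be the solution of $Lf=h$. By elliptic regularity, $f$ and its derivatives are bounded. We have
\[
f=(1-\Delta)^{-1}\big(Q^2(2f+\bar f)+h\big),
\]
and the kernel of $(1-\Delta)^{-1}$ is integrable against $e^{\kappa|y|}$ for every $\kappa<1$. Hence $f\in\cY$, with continuous dependence. Finally, \eqref{null} and $\la|y|^2Q,\Lambda Q\ra=-\|yQ\|_{L^2}^2$ give $-2\la f,Q\ra=\la h,\Lambda Q\ra=\frac12b$.
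\end{proof}

\begin{Lemma}\label{coerc}
Let $p\in\cP$ with $\lambda$ small, and let $\cL$ be given by \eqref{defL} with $R=[Q]$. Then every even $w\in H^1(\T^2)$ satisfies
\[
\la\cL w,w\ra\ge c\|w\|_\lambda^2-C\sum_{Z\in\cZ\cup\{Q\}}\la w,[Z]\ra^2,
\]
with absolute constants $c,C>0$.
\end{Lemma}

\begin{proof}
Choose smooth functions on $\T^2$ with $\chi_0^2+\chi_+^2+\chi_-^2=1$, $\chi_-(x)=\chi_+(-x)$ and $|\nabla\chi_j|\lesssim(\lambda|z|)^{-1}$. We take $\chi_+$ equal to $1$ within distance $\lambda|z|/8$ of $X$, and supported within distance $\lambda|z|/4$. Then
\[
\la\cL w,w\ra=\sum_j\la\cL(\chi_jw),\chi_jw\ra+O(|z|^{-2})\|w\|_{L^2}^2,
\]
and the same identity holds for the form $\|w\|_\lambda^2$.

On the support of $\chi_0$ we have $\lambda R=o(1)$, so this piece is at least $\frac12\|\chi_0w\|_\lambda^2$. The other two pieces are equal. On the support of $\chi_+$ we have $\lambda R=Q(y)+o(1)$. We write $\chi_+w=\lambda^{-1}f(y)$ with compactly supported $f\in H^1(\R^2)$, and apply \eqref{wein} to $f$. Since $w$ is even, $2\la f,Z\ra=\la w,[Z]\ra+o(1)\|w\|_{L^2}$. The Lemma follows.
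\end{proof}

\appendix

\section{A line which passes very close to the lattice}\label{app}

\begin{Lemma}\label{line}
Let $F:[0,\infty)\to[1,\infty)$ be nondecreasing. There are $\alpha\in(0,1)$, $\beta\in\R$ and $K>0$ such that the line $\zeta(t)=(t,\alpha t+\beta)$ satisfies \eqref{dioph}.
\end{Lemma}

\begin{proof}
We choose powers of two $2=q_1<q_2<\cdots$ inductively, and put $t_0=0$, $t_j=q_1+\dots+q_j$. For $j\ge0$ we take $q_{j+2}$ so large that
\[
\epsilon_j:=\frac{q_{j+1}}{q_{j+2}}\le\frac{\exp(-q_{j+1}^2)}{4F(t_{j+1})}.
\]
Then $\epsilon_{j+1}\le1/q_{j+2}\le\epsilon_j/2$. Define
\[
\alpha=\sum_{i\ge1}\frac1{q_i},\qquad r_j=\sum_{i\le j}\frac{q_j}{q_i},\qquad \theta_j=q_j\alpha-r_j,\qquad \delta_j=\sum_{i>j}\theta_i,\qquad \beta=-\delta_0 .
\]
The $r_j$ are odd integers. Moreover $\epsilon_j\le\theta_{j+1}\le2\epsilon_j$ and $\epsilon_j\le\delta_j\le4\epsilon_j$.

For an integer $q\ge0$ we have $\rho(q)=\dist(q\alpha+\beta,\Z)$. Since $t_j\alpha+\beta\equiv-\delta_j$ modulo $1$, we get $\rho(t_j)=\delta_j$. If $q=t_j+k$ with $0<k<q_{j+1}$, then
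\[
q\alpha+\beta\equiv\frac{kr_{j+1}}{q_{j+1}}+\Big(\frac{k\theta_{j+1}}{q_{j+1}}-\delta_j\Big)\mod 1 .
\]
The first term is not an integer, and the bracket has modulus at most $\delta_j\le(2q_{j+1})^{-1}$. Also $\delta_i\ge1/q_{j+1}$ for $i<j$. Consequently
\begin{equation}\label{others}
\rho(q)\ge\frac1{2q_{j+1}}\qquad\text{for all integers }q\in[0,t_{j+1}]\setminus\{t_j,t_{j+1}\}.
\end{equation}
For $|s-q|\le\frac12$ we have $\rho(s)\ge|s-q|$ and $\rho(s)\ge\rho(q)-|s-q|$, so that
\begin{equation}\label{near}
\rho(s)\ge\max\{|s-q|,\ \tfrac12\rho(q)\}.
\end{equation}
In particular $\rho>0$ on $[0,\infty)$.

Now let $t\in[t_j,t_{j+1}]$. Then $\rho_*(t)\le\delta_j\le1/F(t)$, which is the first part of \eqref{dioph}. For the second part we cover $[0,t]$ by the unit intervals centered at the integers $q\in[0,t_{j+1}]$. By \eqref{others} and \eqref{near}, those with $q\ne t_j,t_{j+1}$ contribute to $\int_0^t\rho^{-1}$ at most
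\[
Cq_{j+1}\log q_{j+1}\lesssim\log\frac1{\delta_j}\le\log\frac1{\rho_*(t)} .
\]
On the two remaining intervals we use $\rho(s)\ge\max\{|s-q|,\rho_*(t)\}$ for $0\le s\le t$. They also contribute $O(\log\frac1{\rho_*(t)})$.
\end{proof}

\end{document}
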